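\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\def\bR{\mathbb{R}}\def\bE{\mathbb{E}}\def\bH{\mathbb{H}}\def\bT{\mathbb{T}}
\def\cA{\mathcal{A}}\def\cC{\mathcal{C}}\def\cD{\mathcal{D}}\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}\def\cG{\mathcal{G}}\def\cH{\mathcal{H}}\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}\def\cM{\mathcal{M}}\def\cN{\mathcal{N}}\def\cO{\mathcal{O}}
\def\cQ{\mathcal{Q}}\def\cR{\mathcal{R}}\def\cU{\mathcal{U}}\def\cV{\mathcal{V}}
\def\cY{\mathcal{Y}}\def\eps{\varepsilon}\def\ph{\varphi}\def\wt{\widetilde}
\def\la{\langle}\def\ra{\rangle}
\def\fa{\mathsf{a}}\def\fb{\mathsf{b}}\def\fc{\mathsf{c}}\def\fx{\mathsf{x}}
\def\fP{\mathsf{P}}\def\fd{\mathsf{d}}
\def\vb{\mathbf{b}}\def\vr{\mathbf{r}}\def\vj{\mathbf{j}}
\def\dG{\mathrm{d}\Gamma}\def\dv{\operatorname{div}}
\def\re{\operatorname{Re}}\def\im{\operatorname{Im}}
\newcommand{\np}[1]{\|#1\|_{\rm p}}
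\newcommand{\nv}[1]{\|#1\|_{\rm v}}
\newcommand{\nm}[1]{\|#1\|_{\rm m}}
\newcommand{\nt}[1]{\|#1\|_{T}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{Landau's Criterion for an Impurity in an Interacting \\ Bose Gas in the Thermodynamic Limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A quantum particle is injected into the ground state of a three-dimensional Bose gas with density $\rho$ and pair potential $\rho^{-1}V$, where $\widehat V$ is smooth and compactly supported. Taking first the thermodynamic limit and then $\rho\to\infty$, we derive Landau's criterion from the many-body Schr\"odinger equation. A particle slower than the Landau velocity feels no friction, up to times given by any power of $\rho$. If the Bogoliubov dispersion is strictly convex, a faster particle is slowed down by phonon emission, according to a linear Boltzmann equation that holds for all kinetic times.
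\end{abstract}

\section{Introduction and main result}

Let $\Lambda$ be the three-dimensional torus of side length $L$. It contains a gas of $N=\rho L^3$ bosons and one further particle, the impurity, with mass $m$, position $x_0$ and momentum $p_0=-i\nabla_{x_0}$. The Hamilton operators of the gas and of the coupled system are
\begin{equation}\label{eq:H}
H_N=\sum_{j=1}^N-\Delta_{x_j}+\frac1\rho\sum_{1\le i<j\le N}V(x_i-x_j),\qquad
H=e(p_0)+H_N+\frac1{\rho^{\gamma}}\sum_{j=1}^NU(x_j-x_0),
\end{equation}
with $e(p)=p^2/2m$ and $1/2<\gamma\le1$. They act on $L^2_s(\Lambda^N)$ and on $L^2(\Lambda)\otimes L^2_s(\Lambda^N)$. The potentials are periodizations of real radial functions with
\begin{equation}\label{eq:ass}
\widehat V,\widehat U\in C_c^\infty(\bR^3),\qquad V\ge0,\qquad\widehat V\ge0,\qquad\widehat V(0)>0 .
\end{equation}
The most natural choice is $\gamma=1$, when all pairs of particles interact with comparable strength. Let $\Omega>0$ be the normalized ground state of $H_N$ and $E_N$ its energy. We study $\Psi_t=e^{-itH}(\psi\otimes\Omega)$, first letting $L\to\infty$ at fixed $\rho$ and afterwards $\rho\to\infty$.

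Landau \cite{Lan} explained superfluidity by noting that a body can only lose energy by creating excitations. Conservation of energy and momentum forbids this below a critical velocity. With the dispersion law of Bogoliubov \cite{Bog}, this velocity is
\[
v_c=\inf_{k\ne0}\frac{\eps(k)}{|k|}>0,\qquad\eps(k)=\sqrt{|k|^4+2k^2\widehat V(k)} .
\]
For a faster impurity, the golden rule \cite{TC} predicts that the momentum performs, on the time scale $\rho^{2\gamma-1}$, a jump process with generator
\begin{equation}\label{eq:Q}
\cQ\ph(p)=\frac1{4\pi^2}\int_{\bR^3}\widehat U(k)^2\frac{k^2}{\eps(k)}\,\delta_0\big(e(p)-e(p-k)-\eps(k)\big)\big[\ph(p-k)-\ph(p)\big]dk ,
\end{equation}
where $\delta_0$ is the Dirac measure. The threshold was observed in \cite{Chi}.

Rigorous work has dealt with two halves of this picture separately. The first is the emergence of phonons. Bogoliubov's spectrum was derived for mean-field interactions in \cite{Sei,LNSS,DN}, for singular interactions by Boccato, Brennecke, Cenatiempo and Schlein in \cite{BBCS}, and in the Gross--Pitaevskii regime in \cite{BBCS2}. An impurity was included in \cite{MS,LP,LT}. Closest to our setting is the work of Lampart, Pickl and Spruck \cite{LPS}, who derive the Bogoliubov--Fr\"ohlich dynamics in a large-volume mean-field limit. These works end with an effective Hamiltonian in which the phonons are a free field.

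The second half starts from such an effective model. Ballistic motion and Cherenkov friction were proved for a classical particle coupled to a classical field in \cite{FG1,FG2}. For quantized fields, dressed particles exist at small momenta \cite{HL}, and regular mass shells are absent at supersonic momenta \cite{DFP}. Erd\H{o}s \cite{Erd} derived a linear Boltzmann equation for an electron weakly coupled to free phonons.

To our knowledge, neither frictionless motion nor the law \eqref{eq:Q} has been derived from an interacting many-body Hamiltonian in the thermodynamic limit. The recent results on condensation and depletion in this limit \cite{OA1,OA2} are static, and we do not use them. Our theorem proves both predictions for \eqref{eq:H}. We set $\alpha=\rho^{1/2-\gamma}$ and $\Lambda^*=(2\pi/L)\mathbb Z^3$.

\begin{theorem}\label{thm:main}
Assume \eqref{eq:ass}. Fix $p_1>0$, and let $\psi\in L^2(\Lambda)$ be normalized, with Fourier support in $\{|p|\le p_1\}$.
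\begin{itemize}
\item[a)] Let $p_1<mv_c$ and $A>0$. There is $C>0$ such that, for $\rho$ large and $L\ge L_0(\rho)$, we find a real function $E(p)$, independent of $\psi$, with
\begin{equation}\label{eq:maina}
\big\|\Psi_t-(e^{-itE(p_0)}\psi)\otimes\Omega\big\|\le\alpha(\log\rho)^C+|t|\rho^{-A}\qquad\text{for all }t\in\bR
\end{equation}
and $|E(p)-E_N-\rho^{1-\gamma}\widehat U(0)-e(p)|\le\alpha^2(\log\rho)^C$.
\item[b)] Let $p_1$ be arbitrary. Suppose that, as a function of $r=|k|$,
\begin{equation}\label{eq:conv}
\eps''(r)\ge c\min(r,1)\qquad\text{for some }c>0 .
\end{equation}
Fix $T>0$, $\xi\in\bR^3$ and a bounded continuous $\ph$. Let $\xi_L$ be a point of $\Lambda^*$ closest to $\alpha^2\xi$, and let $\ph_\tau=e^{\tau(i\xi\cdot p/m+\cQ)}\ph$. Then
\begin{equation}\label{eq:mainb}
\lim_{\rho\to\infty}\limsup_{L\to\infty}\sup_{\psi,\;0\le\tau\le T}\Big|\la\Psi_{\tau/\alpha^2},e^{i\xi_L\cdot x_0}\ph(p_0)\Psi_{\tau/\alpha^2}\ra-\la\psi,e^{i\xi_L\cdot x_0}\ph_\tau(p_0)\psi\ra\Big|=0 .
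\end{equation}
\end{itemize}
\end{theorem}

{\it Remarks:}
\begin{itemize}
\item[1)] The jumps in \eqref{eq:Q} decrease $|p|$. Their total rate is
\[
\frac m{2\pi|p|}\int_0^\infty\frac{r^3\widehat U(r)^2}{\eps(r)}\,{\bf1}\Big(\frac{\eps(r)}r+\frac r{2m}<\frac{|p|}m\Big)dr .
\]
Thus $\cQ$ is bounded on the continuous functions on any ball around zero, and $\ph_\tau$ is well defined. Eq.~\eqref{eq:mainb} states, after Fourier transformation in $X=\alpha^2x_0$, that the Wigner measure of the impurity solves $\partial_\tau f+m^{-1}p\cdot\nabla_Xf=\cQ^*f$.
\item[2)] If $\widehat U(0)\ne0$, the rate is positive exactly for $|p|>mv_c$, so that the threshold in a) is sharp under \eqref{eq:conv}. Moreover, $\cQ e$ is continuous and negative for $|p|>mv_c$. Hence the mass of $f_\tau$ in $\{|p|>p_2\}$ is integrable in $\tau$, for every $p_2>mv_c$. Being non-increasing, it tends to zero: the impurity is slowed down to the Landau velocity or below.
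\item[3)] Conditions \eqref{eq:ass} and \eqref{eq:conv} hold for $\widehat V=g*g$, if $g\in C_c^\infty$ is radial, non-negative, non-zero and small enough. Part a) needs no convexity, and it allows roton-like dispersion laws.
\item[4)] Phonons are expected to split on the time scale $\rho$; see \cite{Bel,DLN}. For $\gamma=1$ this is the time scale in b), and the proof has to keep the interaction among phonons.
\item[5)] The theorem concerns high density and weak coupling. It does not cover dilute gases with a fixed potential, and a) does not exclude friction on times longer than every power of $\rho$.
\end{itemize}

Our approach has parallels with that of \cite{BBCS}. There the Hamiltonian is conjugated with exponentials of operators that preserve the number of particles, whose kernels are chosen to cancel the dangerous terms. The result is expanded in nested commutators. A coercive lower bound, matched by an upper bound for the ground state energy, provides the a priori estimates for the remainders. In \cite{BBCS} these estimates involve the total number of excitations, which diverges in the thermodynamic limit. We work per unit volume, and to an order that grows with $\rho$.

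We use two exponentials. The first, $e^W$, is a function of the density fluctuations, as proposed by Bogoliubov and Zubarev \cite{BZ}. Its quadratic part is analogous to the generalized Bogoliubov transformation of \cite{BBCS}. To prove that it describes the true ground state, we construct a solution of a regularized Dean equation \cite{Dea}, driven by the noise of the ground state diffusion. We compare it with the true density through a convexity argument, in the spirit of mean-field games \cite{LL}. The second exponential, $\Phi$, is a Wick ordering with all cumulants; see \cite{LM} for this device. It removes the terms that are unbounded in the volume. We obtain an excitation Hamiltonian on a Fock space, with errors smaller than every power of $\rho^{-1}$, uniformly in $L$.

For a slow impurity we then construct approximate eigenvectors. For a fast one we construct an approximate solution in which phonons are emitted but never absorbed. To show that absorption only produces a self-energy, we combine a pull-through formula \cite{Fro} with smoothing estimates \cite{Kat} and dispersive bounds of the type used in \cite{IO}.

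Section \ref{sec:fock} sets up norms on polynomials in the density. Section \ref{sec:ex} defines the excitation Hamiltonian and states its relation to $H_N$ in Theorem \ref{thm:gene}. Slow and fast impurities are treated in Sections \ref{sec:slow} and \ref{sec:fast}, and Theorem \ref{thm:main} follows in Section \ref{sec:proof}. The proof of Theorem \ref{thm:gene}, which does not involve the impurity, is postponed to Section \ref{sec:gs}.

\section{Fock space and polynomials in the density}\label{sec:fock}

Throughout, $\rho$ is large, $L$ is large depending on $\rho$, and
\[
\lambda=\rho^{-1/2},\qquad M=\lfloor(\log\rho)^{10}\rfloor,\qquad\delta=\lambda^M,\qquad B=M^3,\qquad Q=2M^5 .
\]
Note that $\lambda\le\alpha$. Constants $C,c>0$ do not depend on $\rho,L$. The symbol $\Xi$ denotes a quantity bounded by $M^C$. It may change from line to line, and in $\Xi^j$ it does not depend on $j$. We write $\int dp=L^{-3}\sum_{p\in\Lambda^*}$. Since $L\to\infty$ first, we may replace such sums by integrals for equicontinuous families of integrands with bounded support.

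Fix a smooth even $0\le\chi\le1$ on $\bR$, equal to one on $[-1,1]$ and supported in $[-2,2]$, with $|\widehat\chi(t)|\le Ce^{-\sqrt{|t|}}$. Set $\chi_b(p)=\chi(|p|/b)$. Functions of $p$ act as Fourier multipliers. With $\delta$ as infrared regularization, we define
\[
\omega=\sqrt{(p^2+\delta)^2+2p^2\widehat V},\qquad w=\frac{\widehat V}{\omega+p^2+\delta},\qquad S=\frac{\chi_B^2\,p^2}{\omega} .
\]
Then $0\le\omega-\eps\le\delta$ and
\begin{equation}\label{eq:w}
2p^2w=\omega-p^2-\delta,\quad\tfrac12\widehat V=w(p^2w+p^2+\delta),\quad2\delta w\le\widehat V,\quad\omega^{-1}\le C(1+w).
\end{equation}
Let $\nm a$ be the $L^1(\bR^3)$-norm of the inverse Fourier transform of $a$. It dominates the $L^1(\Lambda)$-norm of the kernel of the multiplier $a$. By Cauchy--Schwarz and Plancherel,
\begin{equation}\label{eq:mult}
\nm a\le C\|a\|_{L^2}^{1/4}\|\Delta a\|_{L^2}^{3/4}.
\end{equation}

\begin{lemma}\label{lm:heat}
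We have $\nm S+\nm{\omega w}\le\Xi$ and, for $1\le b\le10B$ and $t\ge0$,
\begin{equation}\label{eq:heat}
\nm{\chi_be^{-t\omega}}+(1+t)\nm{p\,\chi_be^{-t\omega}}\le\Xi\,e^{-\delta t/2}.
\end{equation}
Without the exponential factor, \eqref{eq:heat} also holds for $\omega-v\cdot p$, locally uniformly in $|v|<v_c$.
\end{lemma}

\begin{proof}
We have $\omega\ge\delta/2+c|p|$, $\omega-v\cdot p\ge(v_c-|v|)|p|$, $|\nabla\omega|\le C(1+|p|)$ and $|\nabla^2\omega|\le C(1+|p|^{-1})$. For $t\ge1$, the two norms in \eqref{eq:mult} are therefore of order $t^{-3/2},t^{1/2}$ for the first multiplier in \eqref{eq:heat}, and $t^{-5/2},t^{-1/2}$ for the second. For $t\le1$ and for $S$ they are at most $\Xi$. Finally, $|\nabla^j(\omega w)|\le C(|p|+\delta)^{-j}$ for $j\le2$, and we apply \eqref{eq:mult} to $C\log(1/\delta)$ dyadic pieces.
\end{proof}

A configuration of the gas defines the measures
\[
\mu=\lambda^2\sum_{j=1}^N\delta_{x_j},\qquad n=\lambda^{-1}(\mu-1).
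\]
We write $n(\phi)=\la n,\phi\ra=\int\phi\,n$ and $n_p=n(e^{ip\cdot x})$. A \emph{polynomial} is a finite sum $F=\sum_d\int F_d(x_1,\dots,x_d)n(x_1)\cdots n(x_d)$, whose kernels are symmetric trigonometric polynomials. It can be evaluated on any field $n$. The variables of a kernel are its \emph{legs}. We say that $F$ has \emph{band} $b$ if $\sum_i|p_i|\le b$ on the Fourier support of all kernels. Let $D_x$ be the derivative with respect to $n(x)$, and set
\begin{gather*}
\Gamma F(x)=\nabla_x\cdot\nabla_{x'}D_xD_{x'}F\big|_{x'=x},\qquad\cN=\la n,D\ra,\qquad H_0=\la\omega n,D\ra,\\
\cG F(n)=\int_0^\infty\big[F(e^{-t\omega}n)-F(0)\big]dt .
\end{gather*}
Thus $\cN$ counts legs, $H_0$ multiplies kernels by $\sum_i\omega(p_i)$, and $H_0\cG F=F-F(0)$. The chain rule gives
\begin{equation}\label{eq:chain}
\nabla_{x_j}F(n)=\lambda(\nabla DF)(x_j),\qquad\sum_j\Delta_{x_j}F(n)=\la n,\Delta DF\ra+\int\mu\,\Gamma F .
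\end{equation}

A \emph{vertex} is a finite sum of operators $\int k(x;x')\,n(x_1)\cdots n(x_r)D_{x'_1}\cdots D_{x'_{r'}}$ with translation invariant kernels. Translation invariant polynomials are vertices without $D$-legs. For a kernel $k$ with $d$ legs, let
\[
|k|=R^d\sup_{t_1,\dots,t_d\ge0}\Big\|\prod_ie^{-t_i\omega(p_i)}k\Big\|_{L^1(\Lambda^d)},
\]
where $R$ is a sufficiently large power of $M$. The supremum prevents a loss $\Xi^d$ at each use of $\cG$. We define $\np F$ as the sum of $|k|$ over the kernels of a polynomial, and $\nv\cO$ as $L^{-3}$ times this sum for a vertex. We write $\nabla_1F$ if the kernels are differentiated in their first leg. These norms are only used for at most $M^3$ legs, each with frequencies at most $4B$.

\begin{lemma}\label{lm:alg}
We have $\np{FG}\le\np F\np G$ and $\nv{[\cO,\cO']}\le\nv\cO\nv{\cO'}$. If each term of $\cO$ has a $D$-leg, then
\begin{gather*}
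\np{\cO F}\le\nv\cO\np F,\qquad\np{\nabla_1\cG F}\le\Xi\np F,\\
\np{\textstyle\int\Gamma\cG F}\le\tfrac12\np F,\qquad\np{\la D,SD\ra F}\le\np F .
\end{gather*}
For translation invariant $F$, these four bounds also hold in the norm $\nv\cdot$.
\end{lemma}

\begin{proof}
The first bound is clear. Suppose that $j\ge1$ legs of a vertex are contracted with another kernel. We use translation invariance for one contracted variable, and Bernstein's inequality $\|f\|_{L^\infty}\le CB^3\|f\|_{L^1}$ for the others. The semigroups in the norm of the result act only on uncontracted legs, so that the supremum factorizes. There are at most $M^{6j}$ such contractions, and each removes $2j$ legs. Together they cost at most $(CM^6B^3/R^2)^j$ times the product of the norms. This proves the bounds for $[\cO,\cO']$ and $\cO F$.

In $\nabla_1\cG F$ we apply \eqref{eq:heat} to the first leg and absorb the other semigroups in the supremum. The time integral gives $C\log(1/\delta)\le\Xi$. In the last two bounds, two legs disappear at a cost $\Xi$ independent of $R$. We gain $R^{-2}$ and choose $R$ large.
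\end{proof}

Polynomials are also vectors in a Fock space $\cF$. With $\sigma=S+1/M$, we set
\[
\|u\|^2=\sum_dd!\int|u_d(p_1,\dots,p_d)|^2\prod_i\sigma(p_i)dp_i\qquad\text{for }u=\sum_d\int u_d(p_1,\dots,p_d)\prod_in_{p_i}dp_i .
\]
Writing $D_x=\int e^{ip\cdot x}\partial_p\,dp$, we have $n_p=\sigma(p)^{1/2}a_p^*$ and $\partial_p=\sigma(p)^{-1/2}a_p$, where $[a_p,a_q^*]=L^3{\bf1}(p=q)$. A vertex with $r\ge1$ legs $n$ and $r'\ge1$ legs $D$ conserves momentum, and its Fourier kernel is bounded by $\nv\cO$. By Cauchy--Schwarz,
\begin{equation}\label{eq:fockbd}
\|\cO u\|\le\Xi^{r+r'}\nv\cO\|u\|\qquad\text{if }\deg u\le M^3 .
\end{equation}
For $r=0$ no such bound holds uniformly in $L$.

\section{The excitation Hamiltonian}\label{sec:ex}

Let $\bE$ be the expectation with respect to $\Omega^2$, and let $\|\cdot\|_r$ be the corresponding $L^r$-norm. The operator
\[
\cL=\Omega^{-1}(H_N-E_N)\Omega=-\sum_j(\Delta_{x_j}+2\vb_j\cdot\nabla_{x_j}),\qquad\vb_j=\nabla_{x_j}\log\Omega,
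\]
is self-adjoint on $L^2(\Omega^2)$. We first look for an approximation $W$ of $\log\Omega$. The interaction in $H_N$ equals $\frac12\la n,Vn\ra+C_L$, with $C_L=\frac12N\widehat V(0)-\frac12L^3V(0)$. By \eqref{eq:chain}, with $\beta=\nabla DW$,
\begin{equation}\label{eq:HW}
\cH_W:=\frac{(H_N-C_L)e^W}{e^W}=\frac12\la n,Vn\ra-\la n,\Delta DW\ra-\int(1+\lambda n)\big(\Gamma W+|\beta|^2\big).
\end{equation}

\begin{lemma}\label{lm:W}
There are real translation invariant polynomials $K_0,\dots,K_M$ such that $W=\sum_j\lambda^jW_j$, with $W_j=\cG K_j$, satisfies $W_0=-\frac12\la n,wn\ra$ and
\begin{equation}\label{eq:HJ}
\cH_W+\delta\cN W=c_LL^3+\cE,\qquad\cE=\sum_{j=M+1}^{2M+1}\lambda^j\cE_j .
\end{equation}
Here $K_j$ and $\cE_j$ have parity $(-1)^j$, degree at most $j+2$, band $C(j+1)$ and norm $\nv\cdot\le\Xi^{j+1}$. The constants obey $|c_L-c_\ell|\le\delta^{-CM}/\ell$ for $L\ge\ell\ge1$.
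\end{lemma}

\begin{proof}
Take $K_0=-\la n,\omega wn\ra$. By \eqref{eq:w}, the term of order $\lambda^0$ on the left of \eqref{eq:HJ} is constant. With $\beta_j=\nabla DW_j$, and $W_j=0$ for $j>M$, the term of order $\lambda^j$ is $H_0W_j-\int\Gamma W_j-T_j$, where
\[
T_j=\int n\,\Gamma W_{j-1}+\sum_{\substack{i+i'=j\\i,i'\ge1}}\int\beta_i\cdot\beta_{i'}+\sum_{i+i'=j-1}\int n\,\beta_i\cdot\beta_{i'} .
\]
For $j\le M$ it is constant if $K_j=T_j+\int\Gamma\cG K_j$. We solve this equation by a finite Neumann series, and we set $\cE_j=-T_j$ for $j>M$.

Every $W_i$ in $T_j$ has a differentiated leg. By Lemma \ref{lm:alg}, the series $a(x)=\sum_{j\ge1}\nv{K_j}x^j$ is therefore majorized, coefficient by coefficient, by $\Xi\,[a^2+x(1+a)^2]$. Induction on partial sums gives $a(x)\le1/(2\Xi)$ at $x=1/(16\Xi^2)$, and the norm bounds follow. The band of each term of $T_j$ is at most the sum of the bands of its factors. Hence $W_j$ has band $4b_0j$ for $j\ge1$, if $\widehat V$ is supported in $|p|\le b_0$. Degree and parity follow by induction.

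Unfolding the recursion, $c_L$ is a sum of at most $M^{CM}$ Riemann sums, each over at most $CM$ momenta of size at most $CM$. Each integrand is independent of $L$. It is a product of at most $CM$ factors $p$, $w(p)$ or $(\sum_i\omega(p_i))^{-1}$, evaluated at signed sums of these momenta. Its Lipschitz norm is thus at most $\delta^{-CM}$.
\end{proof}

With $J(n)=2(\beta-\beta_0)+2\lambda n\beta$, we define the vertex
\begin{equation}\label{eq:A}
\cA=H_0-\int(1+\lambda n)\,\nabla\chi_BD\cdot\nabla\chi_BD-\int J(n)\cdot\nabla\chi_BD=\sum_{j=0}^{M+1}\lambda^j\cA_j .
\end{equation}
Apart from the cutoffs $\chi_B$, the operator $\cA-\delta\cN$ is $\cL$ with $\log\Omega$ replaced by $W$. Next we remove the terms without $n$-legs.

\begin{lemma}\label{lm:Phi}
Let $\cK_0=\frac12\la D,SD\ra$. There is a vertex $\cK=\sum_{j=1}^M\lambda^j\cK_j$, whose terms have no $n$-legs and at least two $D$-legs, such that $\Phi=e^{-\cK_0-\cK}$ satisfies
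\begin{equation}\label{eq:conj}
\Phi^{-1}\cA\Phi=H_0+\cV+\cR,\qquad\cV=\sum_{j\ge1}\lambda^j\cV_j .
\end{equation}
The sum is finite, and each term of $\cV$ has legs of both kinds. The vertices $\cK_j,\cV_j$ have at most $j+2$ legs, parity $(-1)^j$ and norm at most $\Xi^j$. The operator $\cV$ raises degree and band by at most $CM$, and
\[
\np{\Phi^{\pm1}u}\le C\np u,\qquad\np{\cV\cG u}\le\lambda\Xi\np u,\qquad\np{\cR u}+\np{\cR\cG u}\le\delta^c\np u .
\]
\end{lemma}

\begin{proof}
Conjugation with $e^{\cK_0}$ replaces $n$ by $n+SD$ and turns $\cA_0$ into $H_0$. For $j\ge1$, set $\wt\cA_j=e^{\cK_0}\cA_je^{-\cK_0}$. Expanding in nested commutators, we find $\Phi^{-1}\cA\Phi=H_0+[\cK,H_0]+\sum_j\lambda^j\cC_j$, with
\[
\cC_j=\sum_{i\ge0}\frac1{i!}\sum_{\substack{j_0+\dots+j_i=j\\j_0,\dots,j_i\ge1}}\mathrm{ad}_{\cK_{j_1}}\cdots\mathrm{ad}_{\cK_{j_i}}\wt\cA_{j_0} .
\]
Each commutator removes an $n$-leg, so that only $j\le2M^2$ occur. Let $\Pi$ select the terms without $n$-legs. The kernels of $[\cK_j,H_0]$ are those of $\cK_j$ multiplied by $\sum_i\omega(p_i)$. We may thus define recursively $[\cK_j,H_0]=-\Pi\cC_j$ for $j\le M$. Then \eqref{eq:conj} holds with $\cV_j=(1-\Pi)\cC_j$ and $\cR=\sum_{j>M}\lambda^j\Pi\cC_j$.

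In each term of $\cA_j$, $j\ge1$, mark one leg $\nabla D$. It is never contracted, and it is therefore present in every term of $\cC_j$. In particular, terms with a single leg vanish. Let $\|\cdot\|'$ be the vertex norm computed without the marked gradient. Lemmas \ref{lm:alg} and \ref{lm:W} give
\[
\|\wt\cA_j\|'\le\Xi^j,\qquad\|\mathrm{ad}_{\cK_j}\cO\|'\le\nv{\cK_j}\|\cO\|',\qquad\nv{\cK_j}\le\Xi\|\cC_j\|' .
\]
Hence $k(x)=\sum_j\nv{\cK_j}x^j$ and $\sum_j\|\cC_j\|'x^j$ are majorized by $e^{k(x)}\sum_{j\ge1}(\Xi x)^j$. Both are at most one at $x=1/(4\Xi)$, which proves the bounds on the vertices. In $\cV\cG u$ and $\cR\cG u$ we move the marked gradient onto $\cG u$. Lemma \ref{lm:alg} also bounds $\Phi^{\pm1}$. Finally, $\cA$ raises degree and band by at most $CM$, while $\Phi^{\pm1}$ and $\cR$ do not raise them.
\end{proof}

We need some details on the first two orders. The recursion gives $W_1$ the cubic Fourier kernel $w_3/6$, where $w_3=-2\sum_{i<j}p_i\cdot p_j\,w(p_i)w(p_j)/\sum_i\omega(p_i)$. Therefore
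\[
\cV_1=\int\big[g_+(p,q)\,n_pn_q\partial_{p+q}+g_-(p,q)\,n_{p+q}\partial_p\partial_q\big]dp\,dq,
\]
where, for $|p|,|q|\le B/2$ and $k=p+q$,
\begin{equation}\label{eq:g}
\begin{split}
g_+(p,q)&=k\cdot p\,w(p)+k\cdot q\,w(q)-k^2w_3(-k,p,q),\\
g_-(p,q)&=p\cdot q+S(q)g_+(-q,k)+S(p)g_+(-p,k).
\end{split}
\end{equation}
In particular $|g_+|\le C|k|$, and $g_+=0$ unless $\min(|p|,|q|)\le b_0$.

The part of $\cV_2$ with two legs is $\int v_2(k)n_k\partial_k\,dk$. As $L\to\infty$, $v_2$ converges to a real radial function, which on bounded sets satisfies
\begin{equation}\label{eq:v2}
|(k\cdot\nabla_k)^jv_2(k)|\le C_j|k| .
\end{equation}
Indeed, the marked leg gives a factor $k$. The rest is a finite sum of integrals, over bounded sets, of products of factors $p$, $p\,w(p)$, $S(p)$ and $p_1/\sum_i\omega(p_i)$. Under a simultaneous dilation of all momenta, these factors and all their derivatives are bounded, uniformly in $\delta$.

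The next theorem connects these constructions with the true ground state.

\begin{theorem}\label{thm:gene}
On an extension of the probability space $(\Lambda^N,\Omega^2)$ there is a real random field $y$ with the following properties.
\begin{itemize}
\item[a)] If $F$ has degree and band at most $(\log\rho)^4$, then
\[
\|F(n)-F(y)\|_2+\|\cL[F(n)]-(\cA F)(y)\|_2\le\delta^c\np F .
\]
\item[b)] If $F$ has degree and band at most $M^2$, then $\|F(y)\|_2\le\np F$ and
\[
|\bE F(y)-(\Phi^{-1}F)(0)|\le\delta^c\np F .
\]
\item[c)] If $u$ has degree and band at most $M^2/2$, then $\|(\Phi u)(y)\|_2\le2\|u\|+\delta^c\np u$.
\end{itemize}
\end{theorem}

We now add the impurity and pass to its frame \cite{LLP}. Wave functions with total momentum $P$ have the form $L^{-3/2}e^{iP\cdot x_0}G(x_1-x_0,\dots,x_N-x_0)\,\Omega$. The operator $H-E_N-\rho^{1-\gamma}\widehat U(0)$ acts on $G\in L^2(\Omega^2)$ as
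\[
H_P=e(P-\fP)+\cL+\alpha\,n(U),
\]
where $\fP$, the momentum of the gas, is the derivation with $\fP n_p=p\,n_p$. With $\cD_0=\la SU,D\ra$ and $\cD_1=[\cK,n(U)]$ we have $\Phi^{-1}n(U)\Phi=n(U)+\cD_0+\cD_1$. The \emph{excitation Hamiltonian} is
\begin{equation}\label{eq:exc}
\bH_P=e(P-\fP)+H_0+\cV+\alpha\big(n(U)+\cD_0+\cD_1\big).
\end{equation}
Call $u$ \emph{moderate} if its degree and band are at most $(\log\rho)^3$ and $\np u\le\exp((\log\rho)^6)$. For moderate $u,u'$, Theorem \ref{thm:gene} and Lemma \ref{lm:Phi} give
\begin{equation}\label{eq:transfer}
\|(\Phi u)(n)\|_2\le2\|u\|+\delta^c,\qquad\|H_P(\Phi u)(n)-(\Phi u')(n)\|_2\le2\|\bH_Pu-u'\|+\delta^c .
\end{equation}

\section{Dressed states of a slow impurity}\label{sec:slow}

Below the Landau velocity we can solve the eigenvalue equation to any order. Writing the solution as an exponential keeps the infrared singularities under control.

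\begin{prop}\label{prop:slow}
Let $p_1<mv_c$ and $A>0$. For every $|P|\le p_1$ there are a polynomial $F$ and $E_P\in\bR$ such that
\[
\|F(n)-1\|_2\le\alpha\Xi,\qquad\|(H_P-E_P)F(n)\|_2\le\rho^{-A},\qquad|E_P-e(P)|\le\alpha^2\Xi .
\]
\end{prop}

\begin{proof}
Let $v=P/m$ and $\delta'=\rho^{-A-1}$. Fix $j_0$, independent of $\rho$, with $\alpha^{j_0}\le\delta'$. Let $\cA_P=e(P-\fP)-e(P)+\cA+\alpha n(U)$ and $H_v=H_0-v\cdot\fP+\fP^2/2m$. We regard $\lambda/\alpha\le1$ as a fixed coefficient. For a formal power series $Z$ in $\alpha$,
\begin{equation}\label{eq:Z}
e^{-Z}\cA_Pe^Z=H_vZ+(\cA-H_0)Z+\frac{(\fP Z)^2}{2m}-\int(1+\lambda n)(\nabla\chi_BDZ)^2+\alpha n(U).
\end{equation}
On non-constant monomials, the inverse of $H_v+\delta'$ is
\[
\cG'=\int_0^\infty e^{-t\delta'}e^{-t\fP^2/2m}\prod_ie^{-t(\omega(p_i)-v\cdot p_i)}\,dt ,
\]
and we set $\cG'1=0$. The factor $e^{-t\fP^2/2m}$ is an average of translations. On polynomials of bounded degree, Lemma \ref{lm:heat} thus gives $\np{\nabla_1\cG'K}+\delta'\np{\cG'K}\le\Xi\np K$.

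We choose $Z=\sum_{j=1}^{j_0}\alpha^jZ_j$, with $Z_j=\cG'K_j'$, such that the coefficient of $\alpha^j$ in \eqref{eq:Z} equals $E_j-\delta'Z_j$ for a constant $E_j$. This means $K_j'=T_j'+\int\Gamma\cG'K_j'$, where $T_1'=-n(U)$ and $T_j'$ is built from $Z_1,\dots,Z_{j-1}$, each with a differentiated leg. Induction shows that $Z_j$ has degree at most $j$ and band $Cj$, that $\np{K_j'}+|E_j|\le\Xi$, and that $E_1=0$.

The Fourier kernels of $Z_j$ are bounded by $\Xi/(\delta'+\sum_i|p_i|)$, hence by $\Xi\prod_i(\delta'+|p_i|)^{-1}$. We claim that $\|Z_j(y)\|_{2r}\le\Xi$ for every fixed integer $r$. By Theorem \ref{thm:gene} b), it suffices to bound $(\Phi^{-1}|Z_j|^{2r})(0)$. This is a finite sum over partitions of the legs into groups of at least two. In each group the momenta sum to zero, and the kernel of $\cK_0+\cK$ is bounded by $\Xi$. The claim follows because $|p|^{-1}$ is locally square integrable.

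Let $F=\sum_{i\le j_0}\alpha^iF_i$ be the Taylor polynomial of $e^Z$, and let $E'=\sum_j\alpha^jE_j$. Each $F_i$ is a finite sum of products of the $Z_j$, so that $\|F(y)-1\|_2\le\alpha\Xi$. Up to order $\alpha^{j_0}$, $(\cA_P-E')F$ coincides with $-\delta'ZF$. The remaining terms are $\alpha^{j_0+1}n(U)F_{j_0}$, together with $\alpha^i\lambda^j\cA_jF_i$ and $-\alpha^{i+j}E_jF_i$ for $i+j>j_0$. Here $\cA_jF_i$ is a sum of products of factors $Z_{j'}$ with a polynomial of norm at most $\Xi^j$. H\"older's inequality gives $\|((\cA_P-E')F)(y)\|_2\le\Xi\delta'$.

Since $\np F\le\rho^C$, Theorem \ref{thm:gene} a) allows us to replace $y$ by $n$ and $\cA$ by $\cL$. As $H_P$ is self-adjoint, the bound persists with $E_P=e(P)+\re E'$.
\end{proof}

\section{Emission of phonons}\label{sec:fast}

In this section we assume \eqref{eq:conv}, and we fix $p_1$, $T$ and a real $\ph\in C_c^\infty(\bR^3)$. We set
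\[
t_*=T/\alpha^2,\qquad\nt f^2=\alpha^2\int_0^{t_*}\|f(t)\|^2dt,\qquad s_0=\alpha^{-c_1},\qquad\kappa=\alpha^{c_2},
\]
with constants $0<c_2\ll c_1\ll1$.

We consider $\bH=\bigoplus_P\bH_P$ in the laboratory frame and treat the impurity as a second species. States without impurity are allowed. A letter $\fa$ denotes a momentum together with a species, and $\int d\fa$ includes the sum over species. For a phonon, $\fx_\fa=n_p$ and $E(\fa)=\omega(p)$. For the impurity, $\fx_\fa$ creates the wave $e^{ip\cdot x_0}$, $\partial_\fa=\fx_\fa^*$, $E(\fa)=e(p)$ and $\sigma(\fa)=1$. The sum $\fa+\fb$ is an impurity if one of $\fa,\fb$ is. We write $\dG(f)=\int f(\fa)\fx_\fa\partial_\fa\,d\fa$, $\bH_0=\dG(E)$ and
\[
\cV_+=\int G_+(\fa,\fb)\,\fx_\fa\fx_\fb\partial_{\fa+\fb}\,d\fa\,d\fb,\qquad\cV_G=\int G(\fa,\fb)\,\fx_{\fa+\fb}\partial_\fa\partial_\fb\,d\fa\,d\fb .
\]
We use three symmetric kernels. For two phonons, $G_\pm=(\lambda/\alpha)g_\pm$ and $G_\ph=0$. For an impurity with momentum $p$ and a phonon with momentum $k$,
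\[
G_+=\tfrac12\widehat U(k),\qquad G_-=\tfrac12\widehat U(k)S(k),\qquad G_\ph=\tfrac12\widehat U(k)S(k)\big[\ph(p)-\ph(p+k)\big].
\]
Then $\cV_{G_\ph}=[\cD_0,\ph(p_0)]$ and
\begin{equation}\label{eq:Hdec}
\bH=\bH_0+\alpha(\cV_++\cV_{G_-})+\lambda^2\cV_2+\alpha\cD_1+\sum_{j\ge3}\lambda^j\cV_j .
\end{equation}

By \eqref{eq:g} there are constants $E_0=e(p_1)$ and $E_{j+1}\ge E_j+3$ such that $\cV_+$ maps $\{\bH_0\le E_j\}$ into $\{\bH_0\le E_{j+1}\}$. With $d_*=\lfloor(\log\rho)^2\rfloor$, we set
\[
\Theta=\chi(\bH_0/E_{11})\,{\bf1}(\cN\le d_*),\qquad\cF_*=\{\bH_0\le2E_{11},\ \cN\le d_*\} .
\]
On $\cF_*$ we have $\dG(\sigma)\le C$, and all momenta are bounded by a constant $p_*$.

\subsection{Phase space and decay estimates}

A \emph{collision operator} is a normally ordered, momentum conserving monomial with at most four legs, which removes at least two particles and creates at least one. We require that its kernel is bounded by $\Xi$ and that the phonon momenta are at most $4B$. One of the created particles may also be retained as the variable of a vector valued $L^2$-function. We call the operator \emph{soft} if it removes exactly two particles, one of which is a phonon with momentum at most $2\kappa$. These operators are applied to vectors with at most $M$ phonons and bounded total momentum.

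\begin{lemma}\label{lm:kato}
Let $\bH_0'=\dG(E+\alpha^2f)$, with $f$ real and radial for each species and $\|f\|_{C^2}\le1/\alpha$. Let $K_Y=\Xi$ if $Y$ is a collision operator, $K_Y=\kappa\Xi$ if it is soft, and $K_Y=C$ if $Y=(\Theta\cV_+)^*$ on $\cF_*$. For $\alpha^2\le\im z\le1$ and $t\le t_*$,
\begin{gather}
\|Y(\bH_0'-z)^{-1}\|^2\le\frac{CK_Y}{\im z},\qquad\big\|Y|\bH_0'-z|^{-1/2}\big\|^2\le\Xi K_Y,\label{eq:res}\\
\Big\|\int_0^te^{is\bH_0'}Y^*g(s)\,ds\Big\|^2\le CK_Y\int_0^t\|g(s)\|^2ds .\label{eq:kato}
\end{gather}
\end{lemma}

\begin{proof}
Consider two particles with total momentum $k\ne0$ and momenta of length $r\le r_0$ and $r'$. Their phase space measure is $C|k|^{-1}rr'\,dr\,dr'$, restricted to a subset of $\{|r-r'|\le|k|\}$. Both modified dispersions have radial derivative at least $c$ times the radius. At fixed total energy, $r'$ decreases with $r$, and so $r$ lies in an interval of length $2|k|$. It follows that
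\begin{equation}\label{eq:dos}
\text{the distribution of the total energy has density at most }Cr_0 .
\end{equation}
By continuity this includes $k=0$.

Let $I$ be an interval with $|I|\ge\alpha^2$. We write $\la u',Y{\bf1}_I(\bH_0')u\ra$ in terms of wave functions, and we fix the spectators and the total momentum of the colliding particles. By \eqref{eq:dos}, the removed particles range over a set of measure at most $\Xi|I|$, or $C\kappa|I|$ in the soft case. The created particles range over a set of measure at most $\Xi$. We apply Cauchy--Schwarz. Each leg contributes $\dG(\sigma)^{1/2}$, and the kernel is divided by $\sigma$ for each removed particle. This gives $\|Y{\bf1}_I(\bH_0')\|^2\le K_Y|I|$. For $(\Theta\cV_+)^*$ no factor $\Xi$ appears, since momenta and $\dG(\sigma)$ are bounded and $|G_+(\fa,\fb)|\le C\sigma(\fa+\fb)$.

Summing $Y{\bf1}_I|\bH_0'-z|^{-j}Y^*$, $j=1,2$, over intervals of length $\im z$, we obtain \eqref{eq:res}. For \eqref{eq:kato} we follow \cite{Kat}. The Fourier transform of $e^{-\eta|s|}Ye^{-is\bH_0'}u$ is $2\eta Y|\bH_0'-E-i\eta|^{-2}u$. Plancherel and \eqref{eq:res} give $\int e^{-2\eta|s|}\|Ye^{-is\bH_0'}u\|^2ds\le CK_Y\|u\|^2$. We take $\eta=\alpha^2$ and use duality.
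\end{proof}

Let $\zeta(\fa)=\chi_{3p_*}$ for the impurity and $\zeta(\fa)=\chi_{3p_*}(1-\chi_\kappa)$ for a phonon. For $G\in\{G_-,G_\ph\}$, set $G^h(\fa,\fb)=G(\fa,\fb)\zeta(\fa)\zeta(\fb)$. On $\cF_*$, the difference $\cV_G-\cV_{G^h}$ is soft.

\begin{lemma}\label{lm:decay}
If $g$ restricts the integrated particles to the support of $\zeta$, then for $0\le s\le t_*$
\[
\Big|\int_{\fa+\fb=\fc}g\,e^{-is(E(\fa)+E(\fb))}\Big|+\sup_x\Big|\int g\,e^{ix\cdot\fb-isE(\fb)}d\fb\Big|\le\frac{\kappa^{-C}\|g\|_{C^8}}{(1+s)^{5/4}} .
\]
For $L=\infty$ and with $\eps$ in place of $\omega$, this holds for all $s\ge0$.
\end{lemma}

\begin{proof}
Replacing $\omega$ by $\eps$ costs $Cs\delta\|g\|_{L^\infty}$. By Poisson summation we may let $L\to\infty$. By \eqref{eq:conv}, each phase has the form $s\phi$, with $\phi$ convex and $|\nabla\phi(q)-\nabla\phi(q')|\ge c\kappa|q-q'|$ on the support of $g$. The region $|\nabla\phi|\le2s^{-5/12}$ has volume at most $C\kappa^{-3}s^{-5/4}$. We remove it with the cutoff $\chi(s^{5/12}|\nabla\phi|)$ and integrate by parts eight times. Each integration gains $\kappa^{-C}s^{-1/6}$.
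\end{proof}

Using integrals with $L=\infty$, we define the self-energies
\begin{equation}\label{eq:SigG}
\Sigma_G(\fc)=-2i\int_0^{s_0}ds\int_{\fa+\fb=\fc}G^h(\fa,\fb)\,G_+(\fa,\fb)\,e^{-is(E(\fa)+E(\fb)-E(\fc))} .
\end{equation}
By \eqref{eq:g}, the amplitude has $C^8$-norm at most $\kappa^{-C}$ at fixed $\fc$. We replace $\omega$ by $\eps$ in the phase and extend the time integral to infinity. By Lemma \ref{lm:decay},
\begin{equation}\label{eq:ImS}
\im\Sigma_G(\fc)=-2\pi\int_{\fa+\fb=\fc}G^hG_+\,\delta_0\big(E(\fa)+E(\fb)-E(\fc)\big)+O(\alpha^c).
\end{equation}
By \eqref{eq:dos}, removing the cutoff at $\kappa$ costs $C\kappa$. For an impurity we conclude that
\begin{equation}\label{eq:SigQ}
-2\im\Sigma_{G_\ph}(p)=\cQ\ph(p)+O(\alpha^c)\qquad\text{for }|p|\le p_* .
\end{equation}
Set $\Sigma=\Sigma_{G_-}$ for the impurity, and
\[
\Sigma=(1-\chi_{s_0^{-2}})\big(\Sigma_{G_-}+(\lambda/\alpha)^2\chi_{p_*}v_2\big)
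\]
for phonons, with $v_2$ taken at $L=\infty$. By \eqref{eq:g}, \eqref{eq:v2}, \eqref{eq:dos} and \eqref{eq:ImS}, $\Sigma$ is radial and
\begin{equation}\label{eq:Sig}
\|\Sigma\|_{C^8}\le s_0^C,\qquad|\im\Sigma|\le C\sigma .
\end{equation}
Since $|\Sigma_{G_-}(k)|\le Cs_0|k|$ for phonons, the cutoff at $s_0^{-2}$ changes $\Sigma$ by at most $C/s_0$.

\subsection{The approximate evolution}

On $\cF_*$ we define
\[
\bT=\dG(E+\alpha^2\Sigma)+\alpha\Theta\cV_+,\qquad\cU(t)=e^{-it\bT},\qquad u(t)=\cU(t)\psi,
\]
where $\psi$ is viewed as a state without phonons. Let $u^\circ={\bf1}(\bH_0\le E_{10},\,\cN<d_*)u$.

\begin{lemma}\label{lm:apri}
We have $\|\cU(t)\|\le C$ for $0\le t\le t_*$, and $\nt{u-u^\circ}\le C\alpha^8$. Every collision operator satisfies $\nt{Yu}\le\alpha\Xi$, with an additional factor $\kappa^{1/2}$ if it is soft.
\end{lemma}

\begin{proof}
We use Lemma \ref{lm:kato} with $f=\re\Sigma$. By \eqref{eq:Sig}, $\|\dG(\im\Sigma)\|\le C$ on $\cF_*$. Duhamel's formula and \eqref{eq:kato} give $\|\cU(t)\|^2\le C+C\alpha^2\int_0^t\|\cU(s)\|^2ds$, and Gronwall's lemma proves the first bound.

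Let $\im z=C_0\alpha^2$ and $R_z=(\dG(E+\alpha^2\Sigma)-z)^{-1}$. If $C_0$ is large, then $|R_z|\le2|\bH_0'-z|^{-1}$ and $\|\alpha R_z\Theta\cV_+\|\le1/2$. The Laplace transform of $u$ is
\[
\widehat u(z)=\sum_{j=0}^{d_*}(-\alpha R_z\Theta\cV_+)^jR_z\psi .
\]
By Plancherel, $\nt g^2\le C\alpha^2\int\|\widehat g(z)\|^2\,d\re z$ for any $g$. Also $\alpha^2\int\|R_z\psi\|^2\,d\re z\le C$.

The component with $d_*$ phonons is thus $O(2^{-d_*})$. To reach an energy above $E_{10}$, a term of the series must visit each of the ten shells $E_j<\bH_0\le E_{j+1}$, $0\le j\le9$. At least eight of them are at distance at least one from $\re z$, and a step into such a shell has norm at most $C\alpha$. Summing over the steps at which the shells are first visited gives the bound $C\alpha^8$.

Finally, $YR_z\psi=0$, and so $Y\widehat u=-\alpha YR_z\Theta\cV_+\widehat u$. We apply the second bound in \eqref{eq:res} on both sides of $R_z$.
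\end{proof}

The next proposition says that an emitted phonon is either reabsorbed at once or not at all.

\begin{prop}\label{prop:pull}
For $G\in\{G_-,G_\ph\}$ we have $\nt{\cV_Gu-\alpha\,\dG(\Sigma_G)u}\le\alpha^{1+c}$.
\end{prop}

\begin{proof}
By Lemma \ref{lm:apri} we may replace $\cV_G$ by $\cV_{G^h}$. With $E'=E+\alpha^2\Sigma$, let
\[
(Y(s)u)(\fc)=\int_{\fa+\fb=\fc}G^h(\fa,\fb)\,e^{-is(E'(\fa)+E'(\fb))}\partial_\fa\partial_\fb u .
\]
Then $\cV_{G^h}u=\int\fx_\fc(Y(0)u)(\fc)\,d\fc$, and $\|\int\fx_\fc\,g(\fc)\,d\fc\|\le\Xi\|g\|_{L^2(d\fc)}$. We differentiate $\cU(s)Y(s)u(t-s)$ in $s$. The terms with $E'$ cancel, and $Y(t)\psi=0$. Hence
\begin{equation}\label{eq:pull}
Y(0)u(t)=-i\alpha\int_0^t\cU(s)\,[Y(s),\Theta\cV_+]\,u(t-s)\,ds .
\end{equation}
Replacing $u$ by $u^\circ$ on the right, or conversely, costs $\alpha^7\Xi$. On $u^\circ$ we may omit $\Theta$. The canonical commutation relations give $([Y(s),\cV_+]u)(\fc)=l(s,\fc)\,\partial_\fc u+(X(s)u)(\fc)$, with
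\begin{align*}
l(s,\fc)&=2\int_{\fa+\fb=\fc}G^h(\fa,\fb)\,G_+(\fa,\fb)\,e^{-is(E'(\fa)+E'(\fb))},\\
(X(s)u)(\fc)&=4\int d\fa'\,\fx_{\fa'}\int_{\fa+\fb=\fc}G^h(\fa,\fb)\,G_+(\fa',\fb)\,e^{-is(E'(\fa)+E'(\fb))}\,\partial_{\fa'+\fb}\partial_\fa u .
\end{align*}
We claim that
\begin{equation}\label{eq:short}
|l(s,\fc)|+\|X(s)\|\le\Xi\kappa^{-C}(1+s)^{-9/8}\qquad\text{for }s\le t_* .
\end{equation}
By \eqref{eq:Sig}, $\|e^{-is\alpha^2\Sigma}\|_{C^8}\le C(1+s\alpha^2s_0^C)^8\le C(1+s)^{1/16}$ if $c_1$ is small; distinguish $s\le1/\alpha$ from $s>1/\alpha$. The bound for $l$ now follows from Lemma \ref{lm:decay}.

The kernels $G^h$ and $G_+$ are Fourier transforms of measures with total variation at most $\Xi$, because $\nv{\cV_1}\le\Xi$. To bound $X(s)$ we may therefore replace them by plane waves, keeping smooth cutoffs to a neighbourhood of the support of $\zeta$. Up to bounded multipliers, $X(s)$ then acts on $\phi(\fa,\fc')=\partial_{\fc'}\partial_\fa u$ by
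\[
\phi\longmapsto\int g(\fb)\,e^{ix\cdot\fb-isE'(\fb)}\,\phi(\fc-\fb,\fa'+\fb)\,d\fb .
\]
In position space this is multiplication by a function of the relative coordinate. Its supremum is the second quantity in Lemma \ref{lm:decay}. This proves \eqref{eq:short}.

The times $s\ge s_0$ thus contribute $\alpha\Xi\kappa^{-C}s_0^{-1/8}\le\alpha^{1+c}$ to \eqref{eq:pull}. For $s\le s_0$ we use that $X(s)$ is a collision operator. By Lemma \ref{lm:apri} it contributes $\alpha^2s_0\Xi$. In the term with $l$, we replace $E'$ by $E$ and use $\|\bT-\bH_0\|\le C\alpha$, which gives
\[
\cU(s)\partial_\fc u(t-s)=e^{isE(\fc)}\partial_\fc u(t)+O(\alpha s_0\Xi)\qquad\text{in }L^2(d\fc).
\]
For $t\ge s_0$ we obtain $\alpha\Sigma_G(\fc)\partial_\fc u(t)$, with an error $\alpha^2s_0^C\Xi$. The times $t\le s_0$ contribute no more than this to the norm $\nt\cdot$.
\end{proof}

\begin{prop}\label{prop:approx}
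There is $\wt u(t)$ with $\wt u(0)=\psi$, $\|\wt u(t)-u(t)\|\le\alpha^{3/2}\Xi$ for $t\le t_*$, and
\[
\nt{(i\partial_t-\bH)\wt u}\le\alpha^{2+c}.
\]
The components of $u$, $\wt u$ and $\partial_t\wt u$ with total momentum $P$ are moderate polynomials, multiplied by the Fourier coefficient $\widehat\psi(P)$.
\end{prop}

\begin{proof}
The vertex $\cV_2$ consists of $\dG(v_2)$, of collision operators, and of a term $\cV_{31}$ that splits one phonon into three. The operator $\cD_1$ is a superposition, with total weight $\lambda\Xi$, of bounded operators multiplied on the right by $D_{x_0+x}=\int e^{ik\cdot(x_0+x)}\partial_k\,dk$. The latter is a collision operator, since it also changes the momentum of the impurity. From \eqref{eq:Hdec}, \eqref{eq:fockbd}, Lemma \ref{lm:apri} and Proposition \ref{prop:pull} we find
\[
\nt{(\bH-\bT)u-\lambda^2\cV_{31}u}\le\alpha^{2+c}.
\]
Let $\wt u=u+u'$, with $u'(t)=-i\lambda^2\int_0^te^{-(t-s)(i\bH_0+\alpha)}\cV_{31}u(s)\,ds$. Since $\cV_{31}^*$ is a collision operator, \eqref{eq:kato} gives $\|u'(t)\|\le\lambda^2\alpha^{-1/2}\Xi$. Moreover,
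\[
(i\partial_t-\bH)u'=\lambda^2\cV_{31}u-i\alpha u'-(\bH-\bH_0)u'=\lambda^2\cV_{31}u+O(\alpha^{5/2}\Xi).
\]

It remains to prove moderateness. The degree is at most $d_*+2$ and the band is bounded. The Dyson series of $u$ in $\Theta\cV_+$ stops at order $d_*$. By \eqref{eq:mult}, on bounded momenta $e^{-itE}$ has multiplier norm at most $C(1+|t|)^C$, and $e^{-itE'}$ has norm at most $\alpha^{-C}$ for $t\le t_*$. Functions of $P-\fP$ are superpositions of translations. In the norm $\np\cdot$, each free propagator thus costs $\rho^{Cd_*}$. The same holds for $\Theta$, by Fourier inversion and the decay of $\widehat\chi$, while $\cV_+$ costs $\Xi$. The total is $\rho^{Cd_*^2}\le\exp(C(\log\rho)^5)$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We subtract $E_N+\rho^{1-\gamma}\widehat U(0)$ from $H$. In the fiber with total momentum $P$, the initial state is a multiple of the constant function $1$. Proposition \ref{prop:slow} and Duhamel's formula give $\|e^{-itH_P}1-e^{-itE_P}\|_2\le2\alpha\Xi+|t|\rho^{-A}$. Since the fibers are orthogonal, part a) follows.

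We turn to b). Write $\Phi u$ for the many-body vector whose fibers are $(\Phi u_P)(n)$, and set $\wt\Psi_t=\Phi\wt u(t)$. By Proposition \ref{prop:approx} and \eqref{eq:transfer},
\begin{equation}\label{eq:norm}
\nt{(i\partial_t-H)\wt\Psi}\le\alpha^{2+c},\qquad\text{hence}\qquad\sup_{t\le t_*}\|\Psi_t-\wt\Psi_t\|\le C\alpha^c .
\end{equation}
Let $O=e^{i\xi_L\cdot x_0}\ph(p_0)$, with $\ph\in C_c^\infty$ real. It commutes with $H_N$ and with $\Phi$. In the following, errors are measured in $\nt\cdot$. From \eqref{eq:norm},
\begin{equation}\label{eq:heis}
\partial_t\la\wt\Psi,O\wt\Psi\ra=\alpha^2\la\wt\Psi,O\,(i\xi\cdot p_0/m)\wt\Psi\ra+i\alpha\la\wt\Psi,[n(U),O]\wt\Psi\ra+O(\alpha^{2+c}).
\end{equation}

For every polynomial $F$ we have $(\Phi^{-1}n(U)F)(0)=(\Phi^{-1}(\cD_0+\cD_1)F)(0)$. By Theorem \ref{thm:gene} a) and b), we may therefore replace $\bE\,n(U)F$ by $\bE(\cD_0+\cD_1)F$ when $F=\overline{\Phi u_1}\,\Phi u_2$ and $u_1,u_2$ are moderate. We do so in each fiber, for the pairs $(\wt u,O\wt u)$ and $(O^*\wt u,\wt u)$, and we use the Leibniz rule. Note that $D_x$ commutes with $\Phi$.

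In every term coming from $\cD_1$, an operator $D_{x_0+x}$ acts on $\wt u$, $O\wt u$ or $O^*\wt u$. By Lemma \ref{lm:apri} and \eqref{eq:transfer}, these terms sum to $O(\lambda\alpha\Xi)$. The terms coming from $\cD_0$ give
\[
\la\wt\Psi,[n(U),O]\wt\Psi\ra=\la\wt\Psi,\Phi[\cD_0,O]u\ra-\la\Phi[\cD_0,O^*]u,\wt\Psi\ra+O(\alpha^{3/2}\Xi).
\]
Now $[\cD_0,O]=e^{i\xi_L\cdot x_0}\cV_{G_\ph}$ and $[\cD_0,O^*]=e^{-i\xi_L\cdot x_0}\cV_{G_\ph}+O(\alpha^2\Xi)$. Proposition \ref{prop:pull} replaces $\cV_{G_\ph}$ by $\alpha\Sigma_{G_\ph}(p_0)$, which commutes with $e^{i\xi_L\cdot x_0}$ up to $\alpha^2s_0^C$. With \eqref{eq:SigQ} we arrive at
\[
i\alpha\la\wt\Psi,[n(U),O]\wt\Psi\ra=\alpha^2\la\wt\Psi,e^{i\xi_L\cdot x_0}(\cQ\ph)(p_0)\wt\Psi\ra+O(\alpha^{2+c}).
\]

Let $f_\tau(\ph)=\la\wt\Psi_{\tau/\alpha^2},O\wt\Psi_{\tau/\alpha^2}\ra$ and $\cQ_\xi=i\xi\cdot p/m+\cQ$. Integrating \eqref{eq:heis}, we obtain
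\[
f_\tau(\ph)=f_0(\ph)+\int_0^\tau f_{\tau'}(\cQ_\xi\ph)\,d\tau'+o(1),
\]
uniformly in $\psi$ and $\tau\le T$. The functionals $f_\tau$ and the operator $\cQ_\xi$ are uniformly bounded on $C(\{|p|\le p_*\})$. By linearity and density, the identity extends to every fixed continuous $\ph$. We iterate it $j$ times. The remainder is at most $C(CT)^j/j!$, and therefore $f_\tau(\ph)=f_0(e^{\tau\cQ_\xi}\ph)+o(1)$. Together with \eqref{eq:norm}, this proves \eqref{eq:mainb}. \qed

\section{Analysis of the ground state}\label{sec:gs}

It remains to prove Theorem \ref{thm:gene}. We first establish rough local bounds. Then we prove matching upper and lower bounds for $E_N$, and we extract the theorem from the positive terms in the lower bound.

\subsection{Local bounds}

As in \cite[Section 4]{BBCS}, we obtain moment bounds by inserting a weight into an operator lower bound for $H_N-E_N$.

\begin{lemma}\label{lm:loc}
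We have $\|\mu(\mathcal B)\|_Q\le C$ for every unit ball $\mathcal B$, and $\bE|\vb_1|^4\le C$. In particular, if $\phi$ has frequencies at most $10B$, then
\begin{equation}\label{eq:mu}
\|\mu(|\phi|)\|_Q\le\Xi\|\phi\|_{L^1}.
\end{equation}
\end{lemma}

\begin{proof}
The bosonic ground state is also the ground state without symmetry. Let $H_{N-1}$ have the same $\rho$ and $L$. Adding a particle with constant wave function gives $0\le E_N-E_{N-1}\le\widehat V(0)$. Hence $H_N-E_N\ge V_j-\widehat V(0)$, with $V_j=\lambda^2\sum_{i\ne j}V(x_j-x_i)$.

Let $g(x)=e^{-\mathrm{dist}(x,0)}$ and $Y=\mu(g^2)$. We test this inequality with $g(x_j)Y^{k/2}\Omega$, multiply by $\lambda^2$ and sum over $j$. We use $\la G\Omega,(H_N-E_N)G\Omega\ra=\bE|\nabla G|^2$ and $|\nabla Y|^2\le C\lambda^2Y$. Since $V\ge0$ and $V(0)>0$, a decomposition into small cubes and Cauchy--Schwarz give $\lambda^2\sum_jg(x_j)^2V_j\ge cY^2-CY$. Thus
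\[
\bE Y^{k+2}\le C\,\bE Y^{k+1}+Ck^2\lambda^2\,\bE Y^k,
\]
and $\|Y\|_Q\le C(1+Q\lambda)\le C$. Translation invariance and Bernstein's inequality give the bounds on $\mu$.

Next, $(-\Delta_{x_1}+H_{N-1}-E_{N-1})\Omega=(E_N-E_{N-1}-V_1)\Omega$. The operators $-\Delta_{x_1}$ and $H_{N-1}-E_{N-1}$ commute and are non-negative, so that $\|\Delta_{x_1}\Omega\|\le C+\|V_1\|_2\le C$. An integration by parts gives $\int|\nabla_{x_1}\Omega|^4/\Omega^2\le C\|\Delta_{x_1}\Omega\|^2$.
\end{proof}

\subsection{Upper bound}

\begin{prop}\label{prop:up}
We have $E_N-C_L\le(c_L+\delta^c)L^3$.
\end{prop}

\begin{proof}
We first work on a torus of side $\ell\in[e^{M^3},2e^{M^3}]$, chosen so that $N=\rho\ell^3$ is the cube of an integer. Let $(b_1,h_1)=(B,\lambda^{-1/4})$ and $(b_2,h_2)=(3B,\lambda^{-1/2})$, and set
\[
z_{i,t}=h_i^{-1}\chi_{b_i}e^{-t\omega}n,\qquad\cY=\sum_{i=1,2}\int_0^\infty dt\,(1+t)\int z_{i,t}(x)^Q\,dx .
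\]
Suppose that $\cY<1$. There is $t\le b_i^{-2}$ with $\|z_{i,t}\|_{L^Q}\le C$, and hence $\|z_{i,t}\|_{L^\infty}\le C$. By \eqref{eq:mult} we can invert $e^{-t\omega}$. So $|n(\phi)|\le\Xi h_i\|\phi\|_{L^1}$ if $\phi$ has frequencies at most $b_i$. In particular $V*\mu\le C$, so that $\mu$ is bounded on unit balls. Also $|\beta|\le\Xi h_1$ and $|\beta-\beta_0|\le\Xi\lambda h_1^2$.

If $\phi$ has frequencies at most $2b_i$, it follows that $|\int J\cdot\phi|\le\Xi\lambda^{1/4}h_i\|\phi\|_{L^1}$. Here we bound $\lambda n$ by $\Xi\lambda h_2$ for $i=1$ and by $\Xi$ for $i=2$. Let $\cL_W=-\sum_j(\Delta_{x_j}+2\nabla_{x_j}W\cdot\nabla_{x_j})$, which is $\cA-\delta\cN$ without cutoffs. Integration by parts in $t$ gives $H_0\cY\ge\sum_i\iint z_{i,t}^Q$. With \eqref{eq:heat} we find
\[
(\cL_W+Q\delta)\cY\ge\sum_i\iint\Big[z_{i,t}^Q-\lambda^{1/5}e^{-\delta t/2}\big(|z_{i,t}|^{Q-1}+z_{i,t}^{Q-2}\big)\Big]dx\,dt\ge-\frac{C\ell^3}{2^Q\delta}\ge-\delta .
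\]
Let $g=(1-\cY)^{-1}$. Our trial state is $\Psi=e^{W-Ng}$ on $\{\cY<1\}$, extended by zero. It is smooth, and
\begin{equation}\label{eq:loc}
\frac{(H_N-C_\ell)\Psi}\Psi=\cH_W-Ng^2\cL_W\cY+(2Ng^3-N^2g^4)|\nabla\cY|^2\le\cH_W+2Q\delta Ng^2 .
\end{equation}

On $\{\cY<1\}$ we have $|\cE|\le\delta^c\ell^3$. In $W_j=\cG K_j$, the linear monomial vanishes because $\int n=0$. In the other monomials we bound two factors $\chi_{B/2}e^{-t\omega}n$ in $L^2$ and the rest in $L^\infty$. By \eqref{eq:w},
\[
|W-W_0|+|\cN(W-W_0)|\le\Xi\lambda h_1\la n,\chi_{B/2}^2\,\omega^{-1}n\ra\le\tfrac14\la n,wn\ra+\ell^3 .
\]
With $Y=\la n,wn\ra+Ng$, it follows that $e^{-2Y-2\ell^3}\le\Psi^2\le e^{-Y/2+2\ell^3}$. By \eqref{eq:HJ}, the r.h.s.\ of \eqref{eq:loc} is at most $(c_\ell+\delta^c)\ell^3+\Xi\delta Y^2/N$.

If the particles form a cubic lattice, then $n_p=0$ for $|p|\le6B$. If each lies within $\ell^{-10}$ of its lattice site, we still have $\cY\le1/2$ and $Y\le3N$. These configurations fill a fraction $e^{-\Xi N}$ of configuration space. In the normalized state $\Psi$, the probability of $\{Y>a\}$ is therefore at most $e^{\Xi N-a/2}$, and $Y^2$ has expectation at most $\Xi N^2$. This proves the claim on the torus of side $\ell$.

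We pass to large $L$ by a standard localization; compare \cite{BCS}. Choose a smooth $\theta\ge0$ with bounded gradient, equal to one on a cube of side $\ell-1$ and supported in a cube of side $\ell+1$, such that $\sum_{a\in\ell\mathbb Z^3}\theta^2(x+a)=1$. Multiply the periodic ground state by $\prod_j\theta(x_j)$. The result is normalized and has density $\rho\theta^2$. Its kinetic energy increases by $\rho\int|\nabla\theta|^2\le C\rho\ell^2$. Its interaction energy in $\bR^3$ is at most the periodic one, because $V\ge0$.

Take the product of $\lfloor(L-1)/\ell\rfloor^3$ translates of this state, and give the remaining $o(L^3)$ particles a constant wave function. No symmetrization is needed. Different translates interact through their densities, at a cost $C\rho\ell^2$ per cube. As $L\to\infty$, the energy per volume thus increases by at most $C\rho/\ell$. Finally, $|C_L/L^3-C_\ell/\ell^3|\le C/\ell$, and $|c_L-c_\ell|\le\delta$ by Lemma \ref{lm:W}.
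\end{proof}

\subsection{Lower bound}

Let $X(t)$, $t\in\bR$, be the stationary diffusion with generator $-\cL$. Its law at fixed time is $\Omega^2$, and its density field satisfies
\[
dn=\Big[\Delta n-2\lambda\dv\sum_j\vb_j\delta_{X_j}\Big]dt+d\cM,
\]
where the martingale $\cM(\phi)$ has quadratic variation $2\mu(|\nabla\phi|^2)dt$. Let $y^0_t=\int_{-\infty}^t\chi_Be^{-(t-s)\omega}d\cM_s$. The Burkholder--Davis--Gundy inequality in $L^Q$, whose constant is at most $CQ$, together with \eqref{eq:mu} and \eqref{eq:heat}, gives $\|y^0_t(x)\|_Q\le h/4$. Here $h$ is a power of $M$ that does not depend on $R$, and we may assume $R\ge h$.

Let $\theta_h$ truncate a real number to $[-h,h]$. We define $y$ by
\begin{equation}\label{eq:y}
y_t=y_t^0-\int_{-\infty}^t\chi_Be^{-(t-s)\omega}\dv J(\theta_hy_s)\,ds .
\end{equation}
In the supremum norm, $J\circ\theta_h$ is bounded by $\lambda\Xi$ and has Lipschitz constant $\lambda\Xi$. By \eqref{eq:heat}, equation \eqref{eq:y} is a contraction for $y-y^0\in L^\infty(\bR\times\Lambda)$, for every path. Its solution is adapted and has spatial mean zero. The law of $(X,y)$ is invariant under translations in time and space. Moreover $\|y_t(x)\|_Q\le h/3$. Notice that this required no smallness of $n$.

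If $\|\phi\|_{L^1}\le1$, the event $|y(\phi)|>h$ has probability at most $3^{-Q}$. Let $G$ be a product of $d\le M^3$ such variables $y(\phi)$. H\"older's inequality gives, for any random variable $Z$,
\begin{equation}\label{eq:hol}
\|GZ\|_2\le h^d\big(\|Z\|_2+\delta^2\|Z\|_3\big).
\end{equation}
For the same reason, $\vj=J(y)-J(\theta_hy)$ satisfies $\|\vj(x)\|_3\le\delta^2$.

From now on $\beta$ is evaluated at $y$. We set
\[
\nu=n-y,\qquad\vr_j=\vb_j-\lambda\beta(X_j),\qquad\vr=\lambda\sum_j\vr_j\delta_{X_j}.
\]
On frequencies at most $B$, \eqref{eq:w} and \eqref{eq:y} give
\begin{align}
dy&=\big[\Delta y-2\dv((1+\lambda y)\beta)-\delta y+\dv\vj\big]dt+d\cM,\label{eq:dy}\\
\partial_t\nu&=\Delta\nu-\dv(2\vr+2\lambda\nu\beta+\vj)+\delta y .\label{eq:dnu}
\end{align}
Call $\phi$ a \emph{$b$-test function} if it has frequencies at most $b$ and $\|\phi\|_{L^1}\le1$. Lemma \ref{lm:loc} and H\"older's inequality give the rough bound
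\begin{equation}\label{eq:rough}
\|\nu(\phi)\|_Q+\|\vr(\phi)\|_3\le\Xi/\lambda\qquad\text{for $2B$-test functions.}
\end{equation}

\begin{prop}\label{prop:low}
For every $B/2$-test function, $\|\nu(\phi)\|_{5/2}+\|\vr(\phi)\|_{5/2}\le\delta^c$.
\end{prop}

\begin{proof}
Define $\fd\ge0$ by $L^3\fd^2=\bE\big[\sum_j|\vr_j|^2+\la\nu,V\nu\ra+\delta\la y,wy\ra\big]$. We first show that $\fd$ controls $\vr$ and $\nu$.

We have $|\vr(\phi)|^2\le\mu(|\phi|)\sum_j|\phi(X_j)||\vr_j|^2$. By \eqref{eq:mu}, $\mu(|\phi|)\le\Xi$ outside an event of probability $3^{-Q}$, on which we use \eqref{eq:rough}. Translation invariance gives $\|\vr(\phi)\|_2\le\Xi(\fd+\delta)$.

Let $\nu_b$ be the supremum of $\|\nu(\phi)\|_2$ over $b$-test functions, with $b\le B$. Fix $a>0$ such that $\widehat V\ge c$ on the support of $\chi_a$. Then $\|\nu(\chi_a\phi)\|_2\le C\fd$. For $\phi'=(1-\chi_a)\phi$ we have $\|e^{s\Delta}\phi'\|_{W^{1,1}}\le\Xi e^{-cs}$. We apply Duhamel's formula to \eqref{eq:dnu}, starting at time $-\infty$. Since $\beta$ has frequencies at most $CM$, \eqref{eq:hol} yields
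\[
\nu_b\le\Xi(\fd+\delta)+\lambda\Xi\,\nu_{b+CM}.
\]
After $3M$ iterations we use \eqref{eq:rough}, and we obtain
\begin{equation}\label{eq:nub}
\nu_{B/2}\le\Xi(\fd+\delta).
\end{equation}
By interpolation with \eqref{eq:rough}, it now suffices to prove $\fd\le\delta^c$.

A prime will denote the derivative in the direction $\nu$, so that $W'=\la\nu,DW(y)\ra$. All polynomials are evaluated at $y$. Since \eqref{eq:dnu} contains no noise, It\^o's formula shows that $W+W'$ has the drift
\begin{align*}
&\la n,\Delta DW\ra+2\lambda\sum_j\vb_j\cdot\beta(X_j)+\la y,\Delta DW'\ra+2\int(1+\lambda y)\beta\cdot\nabla DW'\\
&\qquad+\la DW',\dv\vj-\delta y\ra+\int\mu\,\Gamma(W+W').
\end{align*}
Its expectation vanishes by stationarity. If we add $\cH_W+\cH_W'$, computed from \eqref{eq:HW}, we get
\[
\sum_j\big(|\vb_j|^2-|\vr_j|^2\big)+\frac12\la n,Vn\ra-\frac12\la\nu,V\nu\ra+\lambda\int\nu\,\Gamma W'+\la DW',\dv\vj-\delta y\ra .
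\]
Now $E_N-C_L=\bE[\sum_j|\vb_j|^2+\frac12\la n,Vn\ra]$ and $(\cN W)'=W'+\la DW',y\ra$. With \eqref{eq:HJ} we arrive at the exact identity
\begin{equation}\label{eq:id}
\begin{split}
E_N-C_L-c_LL^3=\bE\Big[&\sum_j|\vr_j|^2+\frac12\la\nu,V\nu\ra+\delta\la y+\nu,wy\ra\\
&-\delta\la y+\nu,D(W-W_0)\ra-\lambda\int\nu\,\Gamma W'+\cE+\cE'+\int\vj\cdot\nabla DW'\Big].
\end{split}
\end{equation}
Since $2\delta w\le\widehat V$, the first line is at least $L^3\fd^2/4$. The last three terms are $O(\delta^cL^3)$, by Lemma \ref{lm:W} and \eqref{eq:rough}. The term with $\Gamma W'$ contains two factors $\nu$, with frequencies at most $CM$. By \eqref{eq:hol} and \eqref{eq:nub}, it is bounded by $\lambda\Xi(\fd^2+\delta)L^3$.

In the remaining term we insert $W_j=\cG K_j$. Linear monomials vanish, because $y$ and $\nu$ have mean zero. Let $\bar\nu=\chi_{B/4}\nu$. Every other monomial contains the factor $e^{-t\omega}(y+\bar\nu)$ and at least one factor $e^{-t\omega}y$. We apply Cauchy--Schwarz to these two and \eqref{eq:hol} to the others. By \eqref{eq:w} and \eqref{eq:nub}, the result is bounded by
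\[
\lambda\Xi\,\delta\int_0^\infty\bE\big[\|e^{-t\omega}y\|_{L^2}^2+\|e^{-t\omega}\bar\nu\|_{L^2}^2\big]dt+\delta L^3\le(\lambda\Xi\,\fd^2+\delta^c)L^3 .
\]
Thus $E_N-C_L-c_LL^3\ge(\fd^2/8-\delta^c)L^3$. Proposition \ref{prop:up} gives $\fd\le\delta^c$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:gene}}

We take $y=y_0$, and we identify the configuration of the gas with $X(0)$. By \eqref{eq:chain},
\[
\cL[F(n)]=-\la n,\Delta DF(n)\ra-\int(1+\lambda n)\big(\Gamma F(n)+2\beta\cdot\nabla DF(n)\big)-2\vr(\nabla DF(n)).
\]
If we drop the last term and replace $n$ by $y$, we obtain $((\cA-\delta\cN)F)(y)$. We make the replacement one leg at a time, and likewise in $F(n)$. Each error contains a factor $\nu(\phi)$ or $\vr(\phi)$, which we bound with Proposition \ref{prop:low}. By \eqref{eq:rough} and H\"older's inequality, the other factors cost at most $(\Xi/\lambda)^{\deg F+2}\le\exp(C(\log\rho)^5)$. This is absorbed by $\delta^c$, and a) follows.

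The bound $\|F(y)\|_2\le\np F$ holds for degree at most $M^3$, because $R\ge h$. Suppose that $F$ has band $B/4$. It\^o's formula, \eqref{eq:dy} and stationarity give
\[
\bE(\cA F)(y)=\bE\Big[\lambda\int\nu\,\Gamma F(y)-\int\vj\cdot\nabla DF(y)\Big]=O\big(\delta^c\np{\nabla_1F}\big).
\]
Let $u(0)=0$ and take $F=\Phi\cG u$. Since $D_x$ commutes with $\Phi$, we have $\np{\nabla_1F}\le\Xi\np u$. By \eqref{eq:conj},
\[
\bE(\Phi u)(y)=-\bE(\Phi\cV\cG u)(y)+O(\delta^c\np u).
\]
The polynomial $\cV\cG u$ again vanishes at zero, and its norm is at most $\lambda\Xi\np u$. If $u$ has degree and band at most $M^2$, we can iterate $M$ times, because degree and band stay below $CM^2\le B/4$. This gives $|\bE(\Phi u)(y)|\le\delta^c\np u$. The choice $u=\Phi^{-1}F-(\Phi^{-1}F)(0)$ proves b).

For c), we apply b) to $F=\overline{\Phi u}\,\Phi u$. Let $D'$ and $D''$ act on the two factors. By the Leibniz rule,
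\[
(\Phi^{-1}F)(0)=e^{\la D',SD''\ra}e^{\mathcal Z}\,\bar u(n')u(n'')\big|_{n'=n''=0},\qquad\mathcal Z=\cK(D'+D'')-\cK(D')-\cK(D'').
\]
Without $e^{\mathcal Z}$, this equals $\sum_dd!\int|u_d|^2\prod_iS(p_i)dp_i$. Since $S\le\sigma$, the corresponding sesquilinear form on $\cF$ has norm at most one. Every term of $\mathcal Z$ conserves momentum and has at least one leg on each factor. By the Cauchy--Schwarz estimate that gave \eqref{eq:fockbd}, composition with $\mathcal Z$ multiplies the norm of a form, on vectors of degree at most $M^2$, by at most $\sum_j\lambda^j\Xi^{j+2}\nv{\cK_j}\le\lambda\Xi$. Therefore
\[
\bE|(\Phi u)(y)|^2\le e^{\lambda\Xi}\|u\|^2+\delta^c\np u^2,
\]
which proves c). \qed

\end{document}
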